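\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Random inertial waves in the 3d Euler equations]{Random inertial waves in the 3d Euler equations stay smooth almost up to the kinetic time}
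\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3d rotating Euler equations on a torus of large size $L$. The data are homogeneous Gaussian fields of amplitude $\eps$, with a spectrum that decays exponentially and vanishes quadratically on the geostrophic plane. Such flows do not decay, and the local theory controls them for a time of about $\eps^{-1}$. We prove that with high probability they remain analytic, and equal the sum of their perturbation series, for a time $\min\{L,\eps^{-2}(\log L)^{-20}\}$. Up to the logarithm this is the kinetic time of wave turbulence. We deduce that the collision operator of inertial wave turbulence gives the leading change of the energy spectrum.

No viscosity, noise or frequency cutoff is added to the equations. The proof uses a hybrid Lagrangian formulation, together with a Gaussian concentration bootstrap that replaces Feynman diagrams.
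\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}
We consider an ideal fluid that rotates about $e_3$ and fills a large periodic box $\T=(\R/2\pi L\mathbb Z)^3$. In the rotating frame its velocity, taken with mean zero, solves
\begin{equation}\label{EC}
\partial_tu+u\cdot\nabla u+e_3\times u+\nabla p=0,\qquad \dv u=0.
\end{equation}
On $\R^3$, rotation stabilizes small localized solutions by making them decay. Our subject is the opposite situation of a statistically homogeneous flow, in which nothing decays.

Let $\Gamma=L^{-1}\mathbb Z^3\setminus\{0\}$, let $\PP$ be the Leray projector, and put $\LL=-\PP(e_3\times\cdot)$. For $s=\pm$ choose unit vectors $h_s(k)\in\mathbb C^3$ with $ik\times h_s(k)=s|k|h_s(k)$ and $h_s(-k)=\overline{h_s(k)}$. The inertial wave $h_s(k)e^{ik\cdot x}$ is an eigenfunction of $\LL$ with eigenvalue $is\Lambda(k)$, where $\Lambda(k)=k_3/|k|$. Our data are
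\begin{equation}\label{data}
u(0)=\eps G,\qquad G(x)=L^{-3/2}\sum_{k\in\Gamma,\,s=\pm}\sqrt{E_s(k)}\,g_s(k)h_s(k)e^{ik\cdot x}.
\end{equation}
The $g_s(k)$ are standard complex Gaussians, independent except that $g_s(-k)=\overline{g_s(k)}$. The spectra $E_\pm$ are even functions with
\begin{equation}\label{spec}
0\le E_\pm(k)\le \Lambda(k)^2e^{-20|k|}.
\end{equation}
The perturbation series of the solution is $\sum_{j\ge1}\eps^ju^{(j)}$, where
\begin{equation}\label{picard}
u^{(1)}(t)=e^{t\LL}G,\qquad u^{(j)}(t)=-\sum_{i=1}^{j-1}\int_0^te^{(t-t')\LL}\PP\big(u^{(i)}\cdot\nabla u^{(j-i)}\big)(t')\,dt'.
\end{equation}
Each step of this recursion loses a derivative. Our main result is that the series converges nevertheless, for a time close to $\eps^{-2}$.

\begin{theorem}\label{main}
There is an absolute constant $L_0$ with the following property. Let $L\ge L_0$ and $1\le T\le L$, and assume \eqref{spec}. Then the event $\mathcal G$ on which
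\begin{equation}\label{mainbd}
\sup_{0\le t\le T,\ |\operatorname{Im}x|<1/2}|u^{(j)}(t,x)|\le(\log L)^{10j}\,T^{(j-1)/2}\qquad\text{for all }j\ge1
\end{equation}
has probability at least $1-L^{-100}$. On $\mathcal G$, for every real $\eps$ with
\[
\eps^2T(\log L)^{20}<1,
\]
the series $u=\sum_j\eps^ju^{(j)}$ converges to a real analytic solution of \eqref{EC}, \eqref{data} on $[0,T]$.
\end{theorem}

This allows us to identify the transfer of energy. For $u=\sum a_s(k)h_s(k)e^{ik\cdot x}$ and test functions $\varphi_\pm$, let $\mathcal E_\varphi(u)=\sum\varphi_s(k)|a_s(k)|^2$. Given a triad $\xi^1+\xi^2+\xi^3=0$ with signs $s_1,s_2,s_3$, put
\[
\lambda_j=s_j|\xi^j|,\qquad E_j=E_{s_j}(\xi^j),\qquad \Phi=\sum_js_j\Lambda(\xi^j),\qquad \mathfrak d=\det\big(h_{s_1}(\xi^1),h_{s_2}(\xi^2),h_{s_3}(\xi^3)\big),
\]
and $(c_1,c_2,c_3)=(\lambda_3-\lambda_2,\lambda_1-\lambda_3,\lambda_2-\lambda_1)$. In weak form, the collision operator of inertial wave turbulence \cite{Ga} is
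\begin{equation}\label{coll}
\mathcal C(E,\varphi)=\pi\sum_{s_1,s_2,s_3}\int_{\R^6}F\,\delta(\Phi)\,d\xi^1d\xi^2,\qquad F=\varphi_{s_1}(\xi^1)|\mathfrak d|^2c_1\big(c_1E_2E_3+c_2E_3E_1+c_3E_1E_2\big).
\end{equation}
Here $\delta(\Phi)$ is the surface measure on $\{\Phi=0,\nabla\Phi\neq0\}$ divided by $|\nabla\Phi|$.

\begin{theorem}\label{kin}
Fix $E_\pm\in C^1(\R^3\setminus\{0\})$ satisfying \eqref{spec} and $|k||\nabla E_\pm(k)|\lesssim e^{-20|k|}$, and fix bounded Lipschitz functions $\varphi_\pm$. Then \eqref{coll} converges absolutely. If $T\to\infty$, $T/L\to0$ and $\eps^2T(\log L)^{60}\to0$, then
\[
\E\Big[\mathbf 1_{\mathcal G}\big(\mathcal E_\varphi(u(T))-\mathcal E_\varphi(u(0))\big)\Big]=\eps^4T\big(\mathcal C(E,\varphi)+o(1)\big).
\]
\end{theorem}

We comment on the context and on the hypotheses.
\begin{enumerate}[leftmargin=*]
\item For small localized axisymmetric data on $\R^3$, Guo, Huang, Pausader and Widmayer \cite{GHPW} obtained lifespans longer than any power of $\eps^{-1}$. Global existence followed in \cite{GPW}, and Ren and Tian \cite{RT} removed the symmetry. These proofs rest on the decay $\norm{\nabla u}_{L^\infty}\lesssim\eps/t$. In our setting the energy is of order $\eps^2L^3$, and $\int_0^T\norm{\nabla u}_{L^\infty}dt$ can be almost as large as $\eps^{-1}$. Regularity cannot be taken for granted, since without rotation singularities from smooth data have now been constructed \cite{OAI,ABC}.

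\item For $\eps^{-2}\le L\le\eps^{-C}$, Theorem \ref{main} gives a lifespan $\gtrsim_C\eps^{-2}|\log\eps|^{-20}$. Equivalently, at rotation speed $K=\eps^{-1}$ the datum $G$ yields a solution for a time $\gtrsim_C K(\log K)^{-20}$. The averaging theory of Babin, Mahalov and Nicolaenko \cite{BMN} concerns a different regime, in which the torus stays fixed as $K\to\infty$.

\item For the cubic Schr\"odinger equation, a law like that of Theorem \ref{kin} was first proved in \cite{BGHS}, and Deng and Hani \cite{DH} derived the full kinetic equation. Work on three-wave systems includes semilinear models \cite{ACG}, lattice models with noise \cite{ST}, and equations with viscosity \cite{Ma}. See \cite{Lu} for the quasilinear MMT model. The closest work on an inviscid fluid is by Deng, Ionescu and Pusateri \cite{DIP}. They control random 2d gravity water waves up to time $\eps^{-8/3+}$, the kinetic scale there being $\eps^{-4}$, and they point out that reaching the kinetic time is open for quasilinear evolutions. Theorem \ref{main} reaches it for \eqref{EC}, up to a logarithm.

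\item The factor $\Lambda^2$ in \eqref{spec} says that the flow consists of waves, with no geostrophic part. The modes with $k_3=0$ do not oscillate. They form a copy of the 2d Euler equations, and kinetic theory is not expected to describe them \cite{Ga,SE}. Resonant triads do not feed them \cite{Gr}. The constants in \eqref{spec} are a normalization, since rescaling space and $\eps$ reduces the case $E_\pm\le C\Lambda^2e^{-c|k|}$ to it. In particular, every $C^2$ spectrum of compact support that vanishes on $\{k_3=0\}$ is covered.

\item The power of $T$ in \eqref{mainbd} is optimal, because $\mathcal C$ is not identically zero. To see this, take $\xi^2=(1,0,1)$, $\xi^3=(0,r,1)$ and signs $(-,-,+)$. Then $\Phi=0$ for some $r>1$, and $c_1\ne0$. Also
\[
|\mathfrak d|=\frac{|\xi^1\times\xi^2|\,|\lambda_1+\lambda_2+\lambda_3|}{2\sqrt2\,|\xi^1||\xi^2||\xi^3|}\neq0 .
\]
If $E_\pm$ consists of small bumps at $\pm\xi^2,\pm\xi^3$ and $\varphi_\pm\ge0$ is a small bump at $\xi^1$, then $\mathcal C(E,\varphi)>0$.

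\item We do not remove the logarithm. Theorem \ref{kin} is therefore the kinetic equation to first order in $\eps^2T$, and not its full nonlinear evolution. We also do not treat finite smoothness, or spectra that are positive on $\{k_3=0\}$.
\end{enumerate}

\subsection{Our method}
\subsubsection*{Choice of unknowns}
In Lagrangian variables the Euler equations lose no derivatives \cite{EM}. In the spirit of Lagrangian mean theory \cite{AM}, we describe $u$ by a mean flow $m$ and a displacement $y$ from its trajectories. Assumption \eqref{spec} lets us take $y$ of size $\eps$ and $m$ of size $\eps^2$, up to logarithms. The main quadratic term then loses no derivative. Every other term contributes to the linearized equation with a coefficient smaller than $1/T$. The one derivative lost by those terms can therefore be paid for by shrinking the radius of analyticity.

\subsubsection*{Linear analysis}
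For the random Schr\"odinger equation, Black, Drogin and Hern\'andez \cite{BDH} obtained square root cancellation in the first Dyson term from the noncommutative Khintchine inequality, and showed that this controls the propagator. We use their idea for the linearization at a free Gaussian wave. The necessary count of near resonances comes from the identities of \cite[Lemma 6.1]{GHPW} for the scaling and rotation vector fields.

\subsubsection*{Nonlinear analysis}
As in \cite{DIP}, we first truncate in frequency. The new step is a bootstrap that transfers the cancellation to the nonlinear solution. As long as the solution has the cancellation, its derivative with respect to the data is bounded and $\frac12$-H\"older in time, once the linear flow is factored out. Applied to an independent copy of the data, this derivative gives a Gaussian field that behaves almost as well as a free wave. The solution has expectation zero by homogeneity. The Maurey--Pisier inequality \cite{Pi} therefore returns the cancellation for the solution itself, with a better constant.

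\subsection{Some notations}
We write $\ell=\log L$ and always assume that $L$ is large. Implicit constants are absolute, except that in Section \ref{sec:kin} they depend on $E_\pm$ and $\varphi_\pm$. For a random variable $\zeta$ we put $\E_\ell\zeta=(\E|\zeta|^\ell)^{1/\ell}$. For $k\in\R^3$ let $k_\h=(k_1,k_2,0)$ and $k_\h^\perp=(-k_2,k_1,0)$. Vector fields may be complex valued, and all unknowns have mean zero. The projectors $\PP$ and $\PP^\perp=\nabla\Delta^{-1}\dv$ vanish on constants. We write $P_{\le N}$ and $P_{>N}$ for the sharp frequency cutoffs.

Sobolev norms refer to the unnormalized Lebesgue measure. Let $\norm f_{H^n_\ul}=\sup_x\norm f_{H^n(B(x,1))}$ and $A=H^3_\ul\subset C^1$. For $n=2,3$ the space $H^n_\ul$ is an algebra, and $\norm{fg}_{H^n}\lesssim\norm f_{H^n_\ul}\norm g_{H^n}$. The operators $\partial_i\partial_j\Delta^{-1}$ are bounded on $L^2$, and their kernels are $O(\operatorname{dist}^{-3})$ off the diagonal. Hence they, and with them $\PP$, $\PP^\perp$ and $\LL$, have norm $O(\ell)$ on every $H^n_\ul$.

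For $\theta\in\R^3$ let $\tau_\theta$ be the complex translation with symbol $e^{\theta\cdot\xi}$. Suppose that a holomorphic map $\mathcal F$ between spaces of functions on $\T$ commutes with real translations, and that $\tau_\theta f$ lies in its domain for $|\theta|<\rho$. Then
\begin{equation}\label{shift}
\mathcal F(\tau_\theta f)=\tau_\theta\mathcal F(f),\qquad|\theta|<\rho .
\end{equation}
This follows by analytic continuation in $a$ of the Fourier coefficients of $\mathcal F(f(\cdot+a))$.

\section{Structure of the Equations and Choice of Unknowns}

\subsection{Null forms}
Our equations will be built from three multilinear operators:
\begin{gather*}
B_1(f,g)=\PP(g_j\nabla f_j),\qquad B_2(f,g)=\nabla\Delta^{-1}(\dv f\dv g-\partial_if_j\partial_jg_i),\\
B_3(f,g,h)=\nabla\Delta^{-1}\det(\nabla f_1,\nabla g_2,\nabla h_3).
\end{gather*}

\begin{lemma}\label{null}
For $B\in\{B_1,B_2,B_3\}$ with arguments $f^1,f^2,\dots$, and for each $i$,
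\[
\norm B_A\lesssim\ell\prod_j\|f^j\|_A,\qquad \norm B_{H^3}\lesssim\|\nabla f^i\|_{H^2}\prod_{j\ne i}\|f^j\|_A .
\]
\end{lemma}
\begin{proof}
We have $\curl B_1(f,g)=\nabla g_j\times\nabla f_j$. So in all three cases $\nabla B$ consists of operators $\partial_a\partial_b\Delta^{-1}$ applied to products of first derivatives, which gives the bounds for $\nabla B$. For $B$ itself we use
\begin{equation}\label{sym}
B_1(f,g)=-B_1(g,f),\qquad B_2(f,g)=B_2(g,f)=\PP^\perp(f\dv g-f\cdot\nabla g),
\end{equation}
as well as $B_3=\PP^\perp(f_1\nabla g_2\times\nabla h_3)$ and its cyclic versions. These formulas let us choose which factor is undifferentiated. We choose one other than $f^i$ and estimate it in $L^\infty$.
\end{proof}

\subsection{Displacement and mean flow}
Let $\KK(Y)=-\frac12B_2(Y,Y)-B_3(Y,Y,Y)$. Expanding the determinant gives
\begin{equation}\label{det}
\PP^\perp Y-\KK(Y)=\nabla\Delta^{-1}\big(\det(I+\nabla Y)-1\big).
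\end{equation}
Our unknown is a pair $z=(y,m)$ of divergence free fields in $A$ with $\norm y_A<\ell^{-2}$. From it we define $Y$ and $v$ by
\begin{align}
Y&=y+\KK(Y),\label{Y}\\
v&=m-\PP(e_3\times Y)-B_1\big(Y,v+\tfrac12e_3\times Y\big)+D\KK(Y)v.\label{v}
\end{align}
By Lemma \ref{null} and the contraction principle, \eqref{Y} has a unique solution with $\norm Y_A\le2\norm y_A$. The linear equation \eqref{v} then has a unique solution in $A$. Both are holomorphic in $z$, commute with translations, and are real when $z$ is real. We study the system
\begin{equation}\label{sys}
\partial_ty=\PP(v-m-m\cdot\nabla Y),\qquad \partial_tm=\LL m-\PP(m\cdot\nabla m).
\end{equation}
To match a given initial velocity $u_0$, we set
\begin{equation}\label{M}
\MM(y,u_0)=\PP(v_0+e_3\times Y)+B_1\big(Y,v_0+\tfrac12e_3\times Y\big),\qquad v_0=u_0\circ(\mathrm{id}+Y).
\end{equation}
When $Y$ is complex, the composition means the series $\sum_j\frac1{j!}\nabla^ju_0[Y,\dots,Y]$.

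\begin{proposition}\label{equiv}
Let $(y,m)$ be a real solution of \eqref{sys}, smooth in $x$ and $C^1$ in $t$. Then $X=\mathrm{id}+Y$ is a volume preserving diffeomorphism of $\T$, and $u=v\circ X^{-1}$ solves \eqref{EC}. If $m(0)=\MM(y(0),u_0)$ for a real divergence free $u_0$ of mean zero, then $u(0)=u_0$.
\end{proposition}
\begin{proof}
Since $\nabla Y$ is small, $X$ is a diffeomorphism. By \eqref{det} and \eqref{Y} it preserves volume. Differentiating \eqref{det} shows that, for a field $w$,
\begin{equation}\label{tang}
\dv(w\circ X^{-1})=0\iff\PP^\perp w=D\KK(Y)w .
\end{equation}
By \eqref{v}, the field $v$ has this property and has mean zero. So $u$ is divergence free with mean zero.

Put $w=(\partial_t+m\cdot\nabla)X$. It satisfies \eqref{tang}, because $X(t)$ and the flow of $m$ both preserve volume. It has mean zero, and $\PP w=\PP v$ by \eqref{sys}. Thus $w-v=D\KK(Y)(w-v)$, which forces $w=v$. In other words, $X$ maps trajectories of $m$ to trajectories of $u$.

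Write $\varpi_u=du^\flat+dx_1\wedge dx_2$ for the absolute vorticity. A divergence free field of mean zero solves \eqref{EC} exactly when its flow transports this form. We have $X^*u^\flat=(v+v_j\nabla Y_j)^\flat$ and
\[
X^*(dx_1\wedge dx_2)-dx_1\wedge dx_2=d\big(e_3\times Y+\tfrac12(e_3\times Y)_j\nabla Y_j\big)^\flat .
\]
Hence the curl of \eqref{v} says that $X^*\varpi_u=\varpi_m$. Now $m$ solves \eqref{EC}, so it transports $\varpi_m$. Therefore $u$ transports $\varpi_u$.

Finally, $u_0\circ X(0)$ has mean zero, and it solves \eqref{v} at $t=0$ by \eqref{M} and \eqref{tang}. By uniqueness it equals $v(0)$.
\end{proof}

Inserting \eqref{v} in \eqref{sys} gives
\begin{equation}\label{yeq}
\partial_ty=-\PP(e_3\times Y)-B_1\big(Y,v+\tfrac12e_3\times Y\big)-\PP(m\cdot\nabla Y).
\end{equation}
We single out the part that is quadratic in $y$, and write \eqref{sys} as
\begin{equation}\label{zeq}
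\begin{gathered}
\partial_tz=\LL z+\mathcal N(z),\qquad\mathcal N(z)=(Q(y),0)+R(z),\\
Q(y)=\tfrac12\PP\big(e_3\times B_2(y,y)\big)-B_1\big(y,\LL y+\tfrac12e_3\times y\big).
\end{gathered}
\end{equation}
By \eqref{sym}, the single derivative in the bilinear map $DQ(y)h$ can be placed either on $y$ or on $h$. Its symbol $\mathfrak q$ at input frequencies $k,p$ therefore satisfies
\begin{equation}\label{symbol}
|\mathfrak q(k,p)|\lesssim\min\{|k|,|p|\}.
\end{equation}

\section{Norms and Overview of Proof}
We fix
\[
N=100\ell,\qquad\eps_*=\ell^{-10}T^{-1/2},\qquad M=\ell^6\eps_*=\ell^{-4}T^{-1/2}.
\]
For $n=2,3$, let $\YY^n$ be the space of divergence free fields with norm $\norm{\mu_n(D)y}_{L^2}$, where $\mu_n(\xi)=|\xi|^{1/2}\langle\xi\rangle^{n-1/2}$. Thus $\norm{\nabla y}_{H^{n-1}}\lesssim\norm y_{\YY^n}\lesssim\norm y_{H^n}$. The half derivative at low frequencies is dictated by \eqref{balance} below. For pairs we put
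\[
\norm z_{\HH^n}^2=\norm y^2_{\YY^n}+T\norm m_{H^n}^2,\qquad\norm z_A=\norm y_A+T^{1/2}\norm m_A .
\]
A path $y(t)$ defines the operators $\VV[y](t)=e^{-t\LL}DQ(y(t))e^{t\LL}$. On piecewise continuous paths we use the norm
\[
\norm z_Z=\sup_{0\le t\le T}\norm{z(t)}_A+\sup_{I\subset[0,T]}|I|^{-1/2}\Big\|\int_I\VV[y](t)\,dt\Big\|_{\YY^3\to\YY^3},
\]
where $I$ ranges over intervals. Its second term measures square root cancellation. The norm is invariant under spatial translations.

Let $\mathcal P$ be the space of divergence free trigonometric polynomials with frequencies in $\Gamma\cap\{|k|\le N\}$. For $y\in\mathcal P$ write $\MM_0(y)=\MM(y,\LL y)$.

\begin{lemma}\label{nonlin}
\begin{enumerate}[label=(\alph*)]
\item $\norm{DQ(y)}_{\YY^3\to\YY^3}\lesssim\ell\norm y_A$.
\item If $\norm z_A<3M$, then $\norm{DR(z)}_{\HH^3\to\HH^2}\lesssim\ell^{-4}T^{-1}$.
\item If $y,h\in\mathcal P$ and $\norm y_A<3M$, then $\norm{D\MM_0(y)h}_{H^3}\lesssim T^{-1/2}\norm h_{H^3}$.
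\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma \ref{null}.

For (b) put $\beta=T^{-1/2}$, so that $\norm m_A\lesssim\beta M$ and $\ell^2M\le\beta$. The first bound of Lemma \ref{null}, applied in \eqref{Y} and \eqref{v}, gives
\[
\norm Y_A\lesssim M,\qquad\norm{Y-y}_A\lesssim\ell M^2,\qquad\norm v_A\lesssim\ell M,\qquad\norm{v-\LL y}_A\lesssim\beta M .
\]
Let a prime denote the derivative in a direction $(y',m')$ of unit $\HH^3$ norm. Then $\norm{\nabla y'}_{H^2}\lesssim1$ and $\norm{m'}_{H^3}\le\beta$. We differentiate \eqref{Y} and \eqref{v} and use the second bound of Lemma \ref{null}:
\[
\norm{Y'-y'}_{H^3}\lesssim M\norm{\nabla Y'}_{H^2},\qquad\norm{v'-\LL y'}_{H^3}\lesssim\beta+\ell M\norm{\nabla Y'}_{H^2}+M\norm{\nabla v'}_{H^2}.
\]
After absorption we obtain
\[
\norm{\nabla Y'}_{H^2}+\norm{\nabla v'}_{H^2}\lesssim1,\qquad\norm{Y'-y'}_{H^3}\lesssim M,\qquad\norm{v'-\LL y'}_{H^3}\lesssim\beta .
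\]
Set $\tilde v=v+\frac12e_3\times Y$ and $\tilde y=\LL y+\frac12e_3\times y$. By \eqref{yeq}, the first component of $R$ is
\[
\PP\Big(e_3\times\big[\tfrac12B_2(Y-y,Y+y)+B_3(Y,Y,Y)\big]\Big)-B_1(Y-y,\tilde v)-B_1(y,\tilde v-\tilde y)-\PP(m\cdot\nabla Y).
\]
The derivative of each null form is $O(\ell M^2+\beta M)$ in $H^3$, and that of the last term is $O(\beta M)$ in $H^2$. The derivative of $\PP(m\cdot\nabla m)$ is $O(\beta^2M)$ in $H^2$. Since $\beta M=\ell^{-4}T^{-1}$, this proves (b).

For (c), note that the linear terms in \eqref{M} cancel:
\[
\MM_0(y)=\PP(v_0-\LL y)+\PP\big(e_3\times(Y-y)\big)+B_1\big(Y,v_0+\tfrac12e_3\times Y\big).
\]
By Bernstein's inequality, $\nabla^j$ costs at most $(CN)^j$ on $\mathcal P$, both in $A$ and in $H^3$. Since $NM\ll1$, the series for $v_0$ converges and $\norm{v_0}_A\lesssim\ell M$. Its derivative in the direction $h$ satisfies $\norm{v_0'-\LL h}_{H^3}\lesssim\ell NM\norm h_{H^3}$. Hence $\norm{D\MM_0(y)h}_{H^3}\lesssim\ell NM\norm h_{H^3}\lesssim\beta\norm h_{H^3}$.
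\end{proof}

From (a) and $T\le L$ we also have the crude bounds
\begin{equation}\label{crude}
L^{-1/2}\norm z_A\lesssim\norm z_{\HH^3}\lesssim L^{3/2}\norm z_A,\qquad\norm z_Z\le L^2\sup_t\norm{z(t)}_{\HH^3}.
\end{equation}

For $y_0\in\mathcal P$ with $\norm{y_0}_A<3M$, let $\bar z[y_0]$ solve the ordinary differential equation
\begin{equation}\label{trunc}
\partial_t\bar z=\LL\bar z+P_{\le N}\mathcal N(\bar z),\qquad\bar z(0)=\big(y_0,P_{\le N}\MM_0(y_0)\big)
\end{equation}
in the domain $\{z\in\mathcal P^2:\norm z_A<3M\}$. Our initial displacement will be $\eps H$, where
\[
H=L^{-3/2}\sum_{|k|\le N,\ k_3\neq0,\ s=\pm}\frac{\sqrt{E_s(k)}}{is\Lambda(k)}\,g_s(k)h_s(k)e^{ik\cdot x}.
\]
This field is real and $\LL H=P_{\le N}G$. By \eqref{spec}, the fraction is at most $e^{-10|k|}$ in modulus. The core of the proof is the following statement.

\begin{proposition}\label{boot}
With probability at least $1-L^{-101}$, the following holds for all $\eps\in\mathbb C$ and $\theta\in\R^3$ with $|\eps|\le\eps_*$ and $|\theta|\le3$. The solution $\bar z[\eps\tau_\theta H]$ exists on $[0,T]$, and its $Z$ norm is at most $M$.
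\end{proposition}

We count near resonances in Section \ref{sec:geom}, and use the count in Section \ref{sec:lin} to bound the $Z$ norm of Gaussian waves. Proposition \ref{boot} is proved in Section \ref{sec:boot}. Theorems \ref{main} and \ref{kin} follow in Sections \ref{sec:CK} and \ref{sec:kin}. The appendix contains two elementary lemmas and the statements of two quoted theorems.

\section{On the Geometry of the Phase}\label{sec:geom}
In this section $\xi\ne0$, $\omega\in\R$, $p=\xi-k$ and $\Phi(k)=\Lambda(k)\pm\Lambda(p)$.

\begin{lemma}\label{sub}
For all $K,\eta>0$,
\[
\big|\{k\in\R^3:\min\{|k|,|p|\}\le K,\ |\Phi-\omega|\le\eta\}\big|\lesssim\eta\log^2(2+\eta^{-1})\,K^3\Big(1+\frac K{|\xi|}\Big).
\]
\end{lemma}
\begin{proof}
We may assume $\eta\le1$. By the symmetry between $k$ and $p$, scaling and dyadic summation, it suffices to prove the bound with $K=1$ for
\[
\mathcal S=\{\tfrac12\le|k|\le1,\ |\Phi-\omega|\le\eta\}.
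\]
Rotate about $e_3$ so that $\xi=(a,0,b)$ with $a\ge0$, and let
\[
\sigma=k_3p_\h-p_3k_\h=(ak_3-bk_1,-bk_2,0).
\]
We have $\nabla\Lambda(k)=|k|^{-3}(|k_\h|^2e_3-k_3k_\h)$, and $\nabla\Lambda(p)$ is orthogonal to $p$ and to $p_\h^\perp$. As in \cite[Lemma 6.1]{GHPW}, this gives
\begin{equation}\label{vf}
p\cdot\nabla\Phi=-\frac{k_\h\cdot\sigma}{|k|^3},\qquad p_\h^\perp\cdot\nabla\Phi=-\frac{k_\h\cdot\sigma^\perp}{|k|^3}.
\end{equation}

For dyadic $r,d\le1$ put $D=a+|b|r$ and
\[
\mathcal S_{r,d}=\mathcal S\cap\{r/2<|k_\h|\le r,\ dD/2<|\sigma|\le dD\}.
\]
These sets cover $\mathcal S$ up to a null set. Each lies in the symmetric convex body
\[
\mathsf C=\{V\in\R^3:|V_3|\le1,\ |V_\h|\le r,\ |aV_3-bV_1|\le dD\}.
\]
We have $|\mathsf C|\lesssim r^2d$, as one sees by integrating first in $V_3$ if $a\ge|b|r$, and first in $V_1$ otherwise. The pieces with $r\le\eta$ or $d\le\eta$ thus have total measure $O(\eta)$. There remain $O(\log^2(2+\eta^{-1}))$ pieces.

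Let $k\in\mathcal S_{r,d}$. The form $aV_3-bV_1$ equals $-\sigma_1$ at $V=p$ and $\sigma_2$ at $V=p_\h^\perp$. Moreover $|p_3|\le1+|b|$ and $|p_\h|\le a+r$. So $p$ and $p_\h^\perp$ both lie in $(1+D/r)\mathsf C$, and \eqref{vf} gives
\[
\sup_{V\in\mathsf C}|V\cdot\nabla\Phi(k)|\gtrsim\frac{rdD}{1+D/r}.
\]
By Lemma \ref{level},
\[
|\mathcal S_{r,d}|\lesssim\eta\,r^2d\,\frac{1+D/r}{rdD}=\eta\Big(1+\frac rD\Big)\le\eta\Big(1+\frac1{|\xi|}\Big).\qedhere
\]
\end{proof}

\begin{lemma}\label{count}
For $\xi\in\Gamma$ and any interval $I$ with $1\le|I|\le L$,
\[
L^{-3}\sum_{k\in\Gamma\setminus\{\xi\},\ |k|\le N}\min\{|k|,|p|,|\xi|\}\,\Big|\int_Ie^{it(\Phi(k)-\omega)}dt\Big|^2\lesssim\ell^6|I|.
\]
\end{lemma}
\begin{proof}
Let $\eta\ge1/L$, and let $K\in[1/L,2N]$ be dyadic. Consider the lattice points with $K/2<\min\{|k|,|p|\}\le K$ and $|\Phi-\omega|\le\eta$. The balls of radius $1/(4L)$ around them are disjoint. On these balls $|\Phi-\omega|\le\eta+C/(LK)\lesssim\eta(1+K^{-1})$. By Lemma \ref{sub}, the sum of $L^{-3}\min\{|k|,|p|,|\xi|\}$ over these points is at most a constant times
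\[
\min\{K,|\xi|\}\,\eta(1+K^{-1})\,\ell^2K^3(1+K/|\xi|)\lesssim\eta\ell^2(K^3+K^4).
\]
The sum over $K$ is $O(\eta\ell^6)$. Now bound the time integral by $\min\{|I|,2/|\Phi-\omega|\}$, and sum over $\eta=2^j/|I|$ with $j\ge0$.
\end{proof}

\section{Linear Estimates for Gaussian Waves}\label{sec:lin}
Here $g$ is a standard Gaussian vector in $\R^d$ with $d\le L^4$. We give $\mathcal P^2$ the $\HH^3$ norm, and let $S:\R^d\to\mathcal P^2$ be a deterministic real linear map. The field $Sg$ need not be homogeneous.

\begin{lemma}\label{free}
$\E_\ell\|e^{t\LL}Sg\|_Z\lesssim\ell^4\norm S$.
\end{lemma}
\begin{proof}
Let $\norm S=1$. The covariance of $Sg$ in the real Hilbert space $\mathcal P^2$ is at most the identity. By Jensen's inequality, adding an independent centered Gaussian can only increase the left side. We may therefore assume that the covariance is the identity. Then $z=e^{t\LL}Sg$ has first component
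\[
y(t,x)=(2\pi L)^{-3/2}\sum_{k\in\Gamma,\,|k|\le N,\,s=\pm}\frac{\gamma_{k,s}+i\tilde\gamma_{k,s}}{\mu_3(k)}\,h_s(k)e^{ik\cdot x+is\Lambda(k)t},
\]
with independent standard real Gaussians $\gamma_{k,s},\tilde\gamma_{k,s}$. The field $T^{1/2}m$ has the same form, with $\langle k\rangle^3$ in place of $\mu_3(k)$.

\emph{Pointwise bounds.} For $i\le1$ and $|\alpha|\le3$, the Gaussian $\partial_t^i\partial_x^\alpha(y,T^{1/2}m)(t,x)$ has variance at most $CL^{-3}\sum_{|k|\le N}(1+|k|^{-1})\lesssim N^3$. By H\"older's inequality in $x$ and Sobolev's inequality in $t$, the $L^\ell([0,T]\times\T)$ norms of these derivatives control $\sup_t\norm z_A$. Hence
\begin{equation}\label{pt}
\E_\ell\sup_t\norm{z(t)}_A\lesssim(TL^3)^{1/\ell}\ell^{1/2}N^{3/2}\lesssim\ell^2 .
\end{equation}
Put $\mathcal T_I=\int_I\VV[y]\,dt$. Intervals of length at most one are handled by \eqref{pt} and Lemma \ref{nonlin}(a). It remains to treat the $O(L^2)$ intervals with integer endpoints.

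\emph{Reduction to finitely many matrices.} Let $\Pi_{p_0}$ project onto the frequencies with $|p-p_0|\le N$. Since $\mathcal T_I$ moves frequencies by at most $N$, almost orthogonality gives $\norm{\mathcal T_I}\lesssim\sup_{p_0\in\Gamma}\norm{\mathcal T_I\Pi_{p_0}}$.

We view $\mu_3(D)\mathcal T_I\Pi_{p_0}\PP\mu_3(D)^{-1}$ as a matrix of $3\times3$ blocks, indexed by $p-p_0$ and $\xi-p_0$, where $\xi=p+k$ is the output frequency. Place the derivative in $DQ$ on $y$. Each block then depends on $p_0$ only through $p/|p|$, $\xi/|\xi|$ and $\mu_3(\xi)/\mu_3(p)$. For $|p_0|\ge L^{20}$, these quantities are within $L^{-19}$ of $p_0/|p_0|$, $p_0/|p_0|$ and $1$. The dependence on them is Lipschitz with constant $O(NT^2|\hat y(0,k)|)$. Also $\sum_k|\hat y(0,k)|\lesssim L^{3/2}\norm{y(0)}_A$. So two such centers whose directions differ by at most $L^{-19}$ give norms that differ by at most $\norm{y(0)}_A$. Up to this acceptable error, we may restrict $p_0$ to a deterministic set of $L^{O(1)}$ points.

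\emph{Matrix variance.} We have $\mathcal T_I=\sum_{k,s}(\gamma_{k,s}+i\tilde\gamma_{k,s})A_{k,s}$, where $A_{k,s}$ maps frequency $p$ to frequency $\xi=p+k$. In the orthonormal basis of $\YY^3$ formed by inertial waves, the squared modulus of an entry of $A_{k,s}$ is at most a constant times
\[
L^{-3}\,\frac{\mu_3(\xi)^2|\mathfrak q(k,p)|^2}{\mu_3(k)^2\mu_3(p)^2}\,\Big|\int_Ie^{it(\pm\Lambda(k)\pm\Lambda(p)\pm\Lambda(\xi))}dt\Big|^2 .
\]
By \eqref{symbol} and $\langle\xi\rangle\lesssim\langle k\rangle\langle p\rangle$,
\begin{equation}\label{balance}
\frac{\mu_3(\xi)^2|\mathfrak q(k,p)|^2}{\mu_3(k)^2\mu_3(p)^2}\lesssim\frac{|\xi|}{|k||p|}\min\{|k|,|p|\}^2\lesssim\min\{|k|,|p|,|\xi|\}.
\end{equation}
Both $\sum A_{k,s}A_{k,s}^*$ and $\sum A_{k,s}^*A_{k,s}$ are diagonal in frequency, with $2\times2$ blocks. Lemma \ref{count} bounds the first by $C\ell^6|I|$. Since $\Lambda$ is odd, the same lemma with $-p$ in place of $\xi$ bounds the second.

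The matrices $\mathcal T_I\Pi_{p_0}$ have size at most $L^4$. Theorem \ref{tropp} and a union bound over $L^{O(1)}$ pairs $(I,p_0)$ now give
\[
\E_\ell\max_{I,p_0}|I|^{-1/2}\norm{\mathcal T_I\Pi_{p_0}}\lesssim\ell^{7/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{moving}
Let $W(t)$ be deterministic linear operators on $\mathcal P^2$ with $W(0)=I$ and $\norm{W(t)-W(t')}\le(|t-t'|/T)^{1/2}$. Then
\[
\E_\ell\|e^{t\LL}W(t)Sg\|_Z\lesssim\ell^5\norm S .
\]
\end{lemma}
\begin{proof}
For disjoint intervals $I$ and paths $z_I$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{l2}
\Big\|\sum_I\mathbf 1_Iz_I\Big\|_Z\le2\Big(\sum_I\norm{z_I}_Z^2\Big)^{1/2}.
\end{equation}
Let $t_j$ be the left endpoint of the dyadic subinterval of $[0,T]$ of length $2^{-j}T$ that contains $t$. Choose $J\lesssim\ell$ with $2^{-J/2}\le L^{-5}$, and write
\[
W(t)=I+\sum_{j=1}^J\big(W(t_j)-W(t_{j-1})\big)+\big(W(t)-W(t_J)\big).
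\]
The $j$-th summand is constant on each of $2^j$ intervals and has norm at most $2^{-j/2}$. By \eqref{l2}, Minkowski's inequality and Lemma \ref{free}, it contributes $O(\ell^4\norm S)$. So does the identity. By \eqref{crude}, the last term contributes at most $L^{-3}\norm S\,\E_\ell|g|\lesssim\norm S$.
\end{proof}

\section{Propagation of the $Z$ Norm}\label{sec:boot}
We now prove Proposition \ref{boot}. Let $\mathcal O\subset\mathcal P$ be the set of $y_0$ for which $\bar z[y_0]$ exists on $[0,T]$ with $\norm{\bar z[y_0]}_Z<2M$. This set is open and translation invariant, it contains $0$, and $\bar z[\cdot]$ is holomorphic on it. Define
\[
\phi(y_0)=\norm{\bar z[y_0]}_Z\quad\text{on }\mathcal O,\qquad\phi=2M\quad\text{off }\mathcal O .
\]
The function $\phi$ is continuous. Indeed, if points of $\mathcal O$ converge to $y_0$, then by Gronwall's inequality their solutions converge uniformly to a solution with datum $y_0$. Its $Z$ norm is at most $2M$, with equality when $y_0\notin\mathcal O$.

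\subsection{The derivative of the flow}
Let $y_0\in\mathcal O$ and $\bar z=(\bar y,\bar m)=\bar z[y_0]$. Then
\begin{equation}\label{jac}
D\bar z[y_0]h=e^{t\LL}W(t)\big(h,P_{\le N}D\MM_0(y_0)h\big),
\end{equation}
where $W(0)=I$ and
\[
\partial_tW=P_{\le N}\big(\VV[\bar y]\oplus0+e^{-t\LL}DR(\bar z)e^{t\LL}\big)W .
\]
By Lemma \ref{nonlin}, this generator has norm at most one on $(\mathcal P^2,\HH^3)$. Its integral over an interval $I$ has norm at most
\[
2M|I|^{1/2}+CN\ell^{-4}|I|/T\le\ell^{-2}(|I|/T)^{1/2}.
\]
By Lemma \ref{young}, $W$ satisfies the hypothesis of Lemma \ref{moving}. By Lemma \ref{nonlin}(c), the pair in \eqref{jac} has $\HH^3$ norm $O(\norm h_{H^3})$.

This has two consequences. First, by \eqref{crude}, $\phi$ is locally Lipschitz on $\mathcal O$ with constant $O(L^2)$ for the $H^3$ norm. It is continuous, and constant off $\mathcal O$, so it is globally Lipschitz with the same constant. Second, let $S:\R^d\to(\mathcal P,H^3)$ be real linear and let $g'$ be a standard Gaussian vector. Then
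\begin{equation}\label{key}
\E_\ell\norm{D\bar z[y_0]Sg'}_Z\lesssim\ell^5\norm S\qquad\text{for every fixed }y_0\in\mathcal O .
\end{equation}

\subsection{Concentration}
Fix $\eps$ and $\theta$ as in Proposition \ref{boot}. Write $\eps\tau_\theta H=Sg$, where $g$ is a standard Gaussian vector of dimension $d\lesssim(NL)^3$. Then $\norm S_{\R^d\to H^3}\lesssim\eps_*$, and the law of $Sg$ is translation invariant.

Let $\chi$ equal $1$ on $[0,M]$, equal $0$ on $[3M/2,\infty)$, and be affine in between. Put $\Psi(y_0)=\chi(\phi(y_0))\bar z[y_0]$ on $\mathcal O$ and $\Psi=0$ elsewhere. This map is bounded and commutes with translations. So $\E\Psi(Sg)$ is constant in $x$. It also has mean zero, and therefore
\begin{equation}\label{mean}
\E\Psi(Sg)=0 .
\end{equation}

We use the rotation argument of Maurey and Pisier. Let $g'$ be an independent copy of $g$, and let $g_\alpha=g\cos\alpha+g'\sin\alpha$. For each $\alpha$, the pair $(g_\alpha,\partial_\alpha g_\alpha)$ has the same law as $(g,g')$. The path $\alpha\mapsto\Psi(Sg_\alpha)$ is Lipschitz. By the product rule, for almost every $\alpha$,
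\[
\norm{\partial_\alpha\Psi(Sg_\alpha)}_Z\le5\cdot\mathbf 1_{\mathcal O}(Sg_\alpha)\norm{D\bar z[Sg_\alpha]S\partial_\alpha g_\alpha}_Z .
\]
We apply \eqref{key} conditionally on $g_\alpha$. Together with \eqref{mean} and Jensen's inequality, this gives
\[
\E_\ell\norm{\Psi(Sg)}_Z\le\E_\ell\norm{\Psi(Sg)-\Psi(Sg')}_Z\le\int_0^{\pi/2}\E_\ell\norm{\partial_\alpha\Psi(Sg_\alpha)}_Z\,d\alpha\lesssim\ell^5\eps_*=M/\ell .
\]
Since $\norm\Psi_Z=\phi$ wherever $\phi\le M$, Markov's inequality yields
\begin{equation}\label{gap}
\Prob\big(M/2\le\phi(\eps\tau_\theta H)\le M\big)\le(C/\ell)^\ell .
\end{equation}
The right side is smaller than any fixed negative power of $L$.

\subsection{Closing the bootstrap}
Choose an $L^{-7}$-net of $L^{O(1)}$ points in the connected set $\{|\eps|\le\eps_*,|\theta|\le3\}$. With probability at least $1-L^{-101}$, we have $|g|\le L^3$ and the event in \eqref{gap} occurs at no point of the net. In that case $(\eps,\theta)\mapsto\phi(\eps\tau_\theta H)$ is $O(L^5)$-Lipschitz and vanishes at $\eps=0$. Suppose that it took the value $3M/4$. Since $M\ge L^{-1}$, it would then lie in $[M/2,M]$ at a nearby point of the net, which is excluded. So it stays below $3M/4$, and Proposition \ref{boot} is proved. \qed

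\section{Removing the Truncation}\label{sec:CK}
We prove Theorem \ref{main}. We work on the event where the conclusion of Proposition \ref{boot} holds and $|g_s(k)|\le Le^{|k|}$ for all $k,s$. Its probability is at least $1-L^{-100}$. Write $\bar z=(\bar y,\bar m)=\bar z[\eps H]$. By \eqref{shift},
\begin{equation}\label{shifted}
\norm{\tau_\theta\bar z}_Z\le M\qquad\text{for }|\theta|<3,\ |\eps|<\eps_* .
\end{equation}

For $0<\rho\le2$, let $\mathcal B_\rho$ be the real Banach space of holomorphic maps $f:\{|\eps|<\eps_*\}\to\HH^3$ that are real for real $\eps$ and have finite norm
\[
\norm f_\rho=\sup_{|\eps|<\eps_*,\ |\theta|<\rho}\norm{\tau_\theta f(\eps)}_{\HH^3}.
\]
We use the elementary inequality $\sum_{j,\pm}e^{\pm r\xi_j}\ge e^{r|\xi|/\sqrt3}$. With $r=\rho-\rho'$ and with $r=1$ it gives
\begin{equation}\label{cauchy}
\norm f_{\rho'}\lesssim\frac1{\rho-\rho'}\sup_{\eps,\,|\theta|<\rho}\norm{\tau_\theta f}_{\HH^2},\qquad\norm{P_{>N}f}_2\lesssim L^{-50}\sup_{\eps,\,|\theta|<3}\norm{\tau_\theta f}_{\HH^2}.
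\end{equation}

\subsection{The errors}
We want to solve \eqref{zeq} with the datum $z_0=(\eps H,\MM(\eps H,\eps G))$. We claim that
\begin{equation}\label{err}
\norm{z_0-\bar z(0)}_2+\sup_{0\le t\le T}\norm{P_{>N}\mathcal N(\bar z(t))}_2\le L^{-45}.
\end{equation}
By \eqref{shift}, \eqref{shifted} and Lemma \ref{nonlin}, both $\tau_\theta\mathcal N(\bar z)$ and $(0,\tau_\theta\MM_0(\eps H))$ are $O(L^{3/2})$ in $\HH^2$ for $|\theta|<3$. So \eqref{cauchy} controls their high frequency parts. What remains of $z_0-\bar z(0)$ is
\[
\MM(\eps H,\eps G)-\MM_0(\eps H)=\PP r+B_1(Y,r),\qquad r=\eps(P_{>N}G)\circ(\mathrm{id}+Y),
\]
where $Y$ corresponds to $y=\eps H$. We have $\norm{\tau_\theta Y}_A\le2M$. From \eqref{spec}, the bound on $g_s(k)$, and $|k|^j\le j!\,e^{|k|}$, we get
\[
\|\tau_\theta\nabla^jP_{>N}G\|_A\lesssim C^jj!\,L^{5/2}e^{-N}.
\]
The Taylor series for $\tau_\theta r$ thus converges, with $\norm{\tau_\theta r}_A\le L^{-90}$. This proves \eqref{err}.

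\subsection{The exact solution}
Let $U$ solve $\partial_tU=(\VV[\bar y]\oplus0)U$, $U(0)=I$, on the whole space $\HH^3$. Then $\tau_\theta U=U_\theta\tau_\theta$, where $U_\theta$ solves the same equation with $\tau_\theta\bar y$ in place of $\bar y$. By \eqref{shifted} and Lemma \ref{young}, $\norm{U_\theta(t)-I}\le\frac12$. Hence $U(t)$ and $U(t)^{-1}$ have norm at most $2$ on each $\mathcal B_\rho$.

We look for a solution of the form
\[
z=\bar z+w,\qquad w=(w_1,w_2)=e^{t\LL}U(t)\big(z_0-\bar z(0)+f(t)\big),\qquad f(0)=0 .
\]
Equation \eqref{zeq} becomes
\[
\partial_tf=\mathcal F(t,f):=U(t)^{-1}e^{-t\LL}\Big[(Q(w_1),0)+R(\bar z+w)-R(\bar z)+P_{>N}\mathcal N(\bar z)\Big].
\]
Suppose that $\norm f_\rho<L^{-10}$ and $|\theta|<\rho$. Then $\norm{\tau_\theta w}_A\le L^{-9}$ by \eqref{crude}, so $\norm{\tau_\theta z}_A<3M$. By \eqref{shift}, Lemma \ref{nonlin}(a),(b), \eqref{cauchy} and \eqref{err}, on this ball we have
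\[
\|\mathcal F(t,f)-\mathcal F(t,\tilde f)\|_{\rho'}\le\frac{\nu}{\rho-\rho'}\|f-\tilde f\|_\rho,\qquad\norm{\mathcal F(t,0)}_\rho\le\frac{\nu L^{-10}}{2-\rho},\qquad\nu=C\ell^{-4}T^{-1}.
\]
The map $\mathcal F$ is continuous in $t$, because $\LL$ is bounded and $\bar z$ is Lipschitz in time. We extend it to be constant in $t$ outside $[0,T]$, and apply Theorem \ref{nishida} to $L^{10}f$ in the time variable $\nu t$. Since $\nu T\le a_0$ for large $L$, we obtain a solution $z\in C^1([0,T];\mathcal B_1)$ with $\norm{\tau_\theta z}_A<3M$ for $|\theta|<1$.

\subsection{Return to Eulerian variables}
By \eqref{shift}, the fields $Y$ and $v$ associated with $z$ are holomorphic in $\eps$ and $x$ for $|\eps|<\eps_*$ and $|\operatorname{Im}x|<1$. There they satisfy $|Y|+|\nabla Y|\lesssim M$ and $|v|\lesssim\ell M$. For $|\operatorname{Im}x|<\frac12$, the equation $a=x-Y(t,a)$ is solved by contraction in $|a-x|\le\frac14$. Therefore $u(t,x)=v(t,a)$ is holomorphic in $(\eps,x)$, with
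\[
|u|\lesssim\ell M=\ell^7\eps_* .
\]
For real $\eps$, Proposition \ref{equiv} shows that $u$ solves \eqref{EC} with datum $\eps G$. In particular $u=0$ at $\eps=0$, by conservation of energy. Comparing powers of $\eps$ in \eqref{EC}, we see that the Taylor coefficients of $u$ satisfy \eqref{picard}. Cauchy's estimate now gives
\[
|u^{(j)}|\le C\ell^7\eps_*^{1-j}\le\ell^{10j}T^{(j-1)/2},
\]
which is \eqref{mainbd}. Finally, whenever \eqref{mainbd} holds and $|\eps|<\eps_*$, the series converges absolutely on the strip, and by \eqref{picard} its sum solves \eqref{EC}. \qed

\section{The Kinetic Law}\label{sec:kin}
We prove Theorem \ref{kin}. From here on, $\Phi$ and $F$ are as in \eqref{coll}.

\subsection{The quartic term}
On $\mathcal G$ we expand $\mathcal E_\varphi(u(T))-\mathcal E_\varphi(u(0))=\sum_{n\ge3}\eps^n\mathcal E^{(n)}$. There is no quadratic term, because the linear flow conserves $\mathcal E_\varphi$. By \eqref{mainbd},
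\[
|\mathcal E^{(n)}|\lesssim n\ell^{10n}T^{(n-2)/2}.
\]
The event $\mathcal G$ is invariant under $G\mapsto-G$, so the odd terms have expectation zero on it. The terms with $n\ge6$ contribute $O(\eps^6T^2\ell^{60})=o(\eps^4T)$.

On the whole probability space, \eqref{picard} gives $|\mathcal E^{(4)}|\lesssim T^2(\sum_k\langle k\rangle^2|\hat G(k)|)^4$. This has $L^2$ norm $O(L^8)$. Hence $\E[\mathbf 1_{\mathcal G^c}|\mathcal E^{(4)}|]\lesssim L^{-42}$, and it suffices to find the limit of $T^{-1}\E\mathcal E^{(4)}$.

Write \eqref{EC} as $\partial_tu=\LL u+\PP(u\times\curl u)$. The profiles $b_j=e^{-is_j\Lambda(\xi^j)t}a_{s_j}(\xi^j)$ then satisfy
\[
\partial_tb_1=\tfrac12\sum\bar{\mathfrak d}\,c_1e^{-it\Phi}\,\bar b_2\bar b_3,\qquad\partial_t\E|b_1|^2=\operatorname{Re}\sum\mathfrak d\,c_1e^{it\Phi}\,\E[b_1b_2b_3].
\]
The sums run over the signed triads in $\Gamma^3$ with a given first mode, and the identities are between formal power series in $\eps$. The moment $\E[b_1b_2b_3]$ vanishes at $t=0$. We differentiate it and apply Wick's formula. The two factors coming from $\partial_tb_j$ cannot be paired with each other, since $\xi^j\ne0$. This gives
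\[
\partial_t\E[b_1b_2b_3]=\eps^4L^{-6}\,\bar{\mathfrak d}\,e^{-it\Phi}\big(c_1E_2E_3+c_2E_3E_1+c_3E_1E_2\big)+O(\eps^6).
\]
Integrating twice, we find
\begin{equation}\label{fejer}
T^{-1}\E\mathcal E^{(4)}=\sum_{s_1,s_2,s_3}L^{-6}\sum_{\substack{\xi^1,\xi^2,\xi^3\in\Gamma\\ \xi^1+\xi^2+\xi^3=0}}F\,\kappa_T(\Phi),\qquad\kappa_T(x)=\frac{1-\cos Tx}{Tx^2}.
\end{equation}
The kernel $\kappa_T$ has integral $\pi$, and $\kappa_T+T^{-1}|\kappa_T'|\lesssim\psi_T$, where $\psi_T(x)=T/(1+T^2x^2)$.

\subsection{Bounds near the resonant set}
Let $\xi_{\min}$ and $\xi_{\max}$ be the smallest and the largest of the $|\xi^j|$. The function $|\mathfrak d|^2$ depends smoothly on the three directions, so
\[
|F|+\xi_{\min}|\nabla F|\lesssim e^{-\xi_{\max}}.
\]
We claim that in addition
\begin{equation}\label{Fnull}
|F|\lesssim e^{-\xi_{\max}}|\nabla\Phi|\min\{1,|\nabla\Phi|\}\qquad\text{where }|\Phi|\le\tfrac12 .
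\end{equation}
It is enough to show that $|\lambda_i-\lambda_j|\lesssim\xi_{\max}^2|\nabla\Phi|$ there. Let $V_j=s_j\nabla\Lambda(\xi^j)$, so that $\nabla\Phi=(V_1-V_3,V_2-V_3)$. The formula for $\nabla\Lambda$ gives
\[
|V_j|=\frac{\sqrt{1-\Lambda(\xi^j)^2}}{|\xi^j|},\qquad\lambda_j=\frac{e_3\cdot V_j}{|V_j|^2}\quad\text{if }V_j\ne0 .
\]
If $|\Phi|\le\frac12$, then $|\Lambda(\xi^j)|\le\frac56$ for some $j$, and for this index $|V_j|\ge1/(2\xi_{\max})$. If $|\nabla\Phi|\ge1/(8\xi_{\max})$, the desired bound is trivial. Otherwise all three $|V_j|$ are at least $1/(4\xi_{\max})$, and
\[
|\lambda_i-\lambda_j|\le\Big|\frac{V_i}{|V_i|^2}-\frac{V_j}{|V_j|^2}\Big|=\frac{|V_i-V_j|}{|V_i||V_j|}\lesssim\xi_{\max}^2|\nabla\Phi| .
\]
This proves \eqref{Fnull}.

Next, use two of the $\xi^j$ as coordinates. For $K\le1$, apply Lemma \ref{level} to the product of a cube of side $K$ with a unit cube. The kernel $\psi_{T'}$ is a superposition of normalized indicator functions, so the integral of $|\nabla\Phi|\psi_{T'}(\Phi)$ over such a box is $O(K^2)$. We sum over boxes and use \eqref{Fnull}, noting that $\psi_{T'}(\Phi)\lesssim1/T'$ where $|\Phi|>\frac12$. For all $K>0$ and $T'\ge1$ we obtain
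\begin{equation}\label{unif}
\int_{\xi_{\min}\le K}\big(e^{-\xi_{\max}/2}|\nabla\Phi|+|F|\big)\psi_{T'}(\Phi)\,d\xi^1d\xi^2\lesssim\min\{K^2,1\}.
\end{equation}

\subsection{Passage to the limit}
We compare \eqref{fejer} with the corresponding integral, cell by cell. Cells that meet $\{\xi_{\min}\le100/L\}$ contribute $O(TL^{-3})$ to both.

Consider any other cell, on which $\xi_{\min}\sim K$ for some dyadic $K\ge1/L$. There $F$ varies by $O(e^{-\xi_{\max}}/(LK))$ and $\Phi$ varies by $O(1/(LK))$. Hence $\kappa_T(\Phi)$ varies by $O\big(\frac T{LK}\psi_{T'}(\Phi)\big)$, where $T'=\min\{T,LK\}$ and $\Phi$ is evaluated at any point of the cell. By \eqref{unif}, the total error is at most a constant times
\[
\frac TL\Big(\int\frac{e^{-\xi_{\max}}}{\xi_{\min}}\,d\xi^1d\xi^2+\sum_K\frac{\min\{K^2,1\}}K\Big)\lesssim\frac TL ,
\]
which tends to zero.

Finally, for small $r$ let $\chi_r$ be continuous, with values in $[0,1]$ and with compact support in $\{\xi_{\min}>0,\nabla\Phi\ne0\}$. Choose it equal to $1$ where $\xi_{\min}\ge r$, $\xi_{\max}\le1/r$ and $|\nabla\Phi|\ge r$. By the coarea formula,
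\[
\int\chi_rF\,\kappa_T(\Phi)\longrightarrow\pi\int\chi_rF\,\delta(\Phi)\qquad\text{as }T\to\infty .
\]
The same holds with $|F|$ in place of $F$, so \eqref{unif} shows that \eqref{coll} converges absolutely. By \eqref{Fnull} and \eqref{unif},
\[
\int(1-\chi_r)|F|\,\kappa_T(\Phi)\lesssim r+T^{-1}.
\]
Letting first $T\to\infty$ and then $r\to0$ completes the proof. \qed

\appendix
\section{Some Useful Lemmata}

\begin{lemma}\label{level}
Let $n\le6$. Let $\Phi$ be a sum of at most three functions $\pm\Lambda\circ\mathsf a$, where each $\mathsf a:\R^n\to\R^3$ is affine and surjective. For every symmetric convex body $\mathsf C\subset\R^n$ and all $x_0\in\R^n$, $\omega\in\R$ and $\eta>0$,
\[
\int_{(x_0+\mathsf C)\cap\{|\Phi-\omega|\le\eta\}}\sup_{V\in\mathsf C}|V\cdot\nabla\Phi|\,dx\lesssim\eta|\mathsf C| .
\]
\end{lemma}
\begin{proof}
The statement is invariant under affine changes of variables. By John's ellipsoid theorem we may therefore take $\mathsf C$ to be a unit cube. The restrictions of such functions $\Phi$ to lines form a semialgebraic family. So each line splits into a uniformly bounded number of intervals on which $\Phi$ is monotone. On each such interval in the direction $x_j$, we have $\int_{|\Phi-\omega|\le\eta}|\partial_j\Phi|\,dx_j\le2\eta$. Now integrate in the other variables and sum over $j$.
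\end{proof}

The next lemma is a borderline form of Young integration. It plays the role of the bounds on the Dyson series in \cite{BDH}.

\begin{lemma}\label{young}
Let $\mathcal A(t)$, $0\le t\le T\le L$, be a continuous family of operators on a Banach space. Assume that $\norm{\mathcal A(t)}\le1$ and that $\|\int_I\mathcal A\|\le\ell^{-2}(|I|/T)^{1/2}$ for all intervals $I$. Then the solution of $W'=\mathcal AW$, $W(0)=I$, satisfies
\[
\norm{W(t)-W(t')}\le\tfrac12(|t-t'|/T)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\Theta<\infty$ be the smallest constant that can replace $\frac12$. Fix $t'<t$. For $r\in[t',t]$, let $r_j$ be the left endpoint of the dyadic subinterval of $[t',t]$ of generation $j$ that contains $r$. In the formula $W(t)-W(t')=\int_{t'}^t\mathcal A(r)W(r)\,dr$ we insert
\[
W(r)=W(t')+\sum_{j=1}^J\big(W(r_j)-W(r_{j-1})\big)+\big(W(r)-W(r_J)\big).
\]
The $j$-th summand is constant on each of $2^j$ intervals, so it contributes at most $\ell^{-2}\Theta(t-t')/T$. It follows that
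\[
\Theta\le\ell^{-2}(1+\Theta)+J\ell^{-2}\Theta+T2^{-J/2}\Theta .
\]
Choosing $J\lesssim\ell$ with $T2^{-J/2}\le\frac14$ gives $\Theta\le2\ell^{-2}$.
\end{proof}

We also use the following two published results.

\begin{theorem}[{\cite[Theorem 1.5]{Tr}}]\label{tropp}
Let $A_j$ be finitely many complex $d_1\times d_2$ matrices, and let $\gamma_j$ be independent standard real Gaussians. Put $\varsigma^2=\max\{\|\sum A_jA_j^*\|,\|\sum A_j^*A_j\|\}$. Then, for $r\ge0$,
\[
\Prob\Big(\Big\|\sum\gamma_jA_j\Big\|\ge r\Big)\le(d_1+d_2)e^{-r^2/(2\varsigma^2)}.
\]
\end{theorem}

\begin{theorem}[\cite{Ni}, with normalized constants]\label{nishida}
There is an absolute constant $a_0>0$ with the following property. Let $(\mathcal B_\rho)_{0<\rho\le2}$ be Banach spaces with $\mathcal B_\rho\subset\mathcal B_{\rho'}$ and $\norm\cdot_{\rho'}\le\norm\cdot_\rho$ for $\rho'<\rho$. For all $\rho'<\rho<2$, let $\mathcal F$ be continuous from $\R\times\{\norm f_\rho<1\}$ to $\mathcal B_{\rho'}$, with
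\[
\|\mathcal F(t,f)-\mathcal F(t,\tilde f)\|_{\rho'}\le\frac{\|f-\tilde f\|_\rho}{\rho-\rho'},\qquad\norm{\mathcal F(t,0)}_\rho\le\frac1{2-\rho}.
\]
Then $f'=\mathcal F(t,f)$, $f(0)=0$, has a solution in $C^1([0,a_0];\mathcal B_1)$ with $\norm{f(t)}_1<1$.
\end{theorem}

\end{document}
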